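\documentclass[10pt]{extarticle}
\usepackage{amsmath, amssymb, amsthm, mathrsfs, enumerate}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\past}{\mathscr{P}}
\newcommand{\Bad}{\mathrm{Bad}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Sparse matrices:\\ the mobility edge of directed Erd\H{o}s--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
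We prove that the eigenvectors of an $n\times n$ matrix with iid $\mathrm{Bernoulli}(d/n)$ entries undergo a sharp localization transition, for every fixed $d>1$. The mobility edge is the circle of radius $\sqrt{d_*}$, where $d_*<1$ solves $d_*\e^{-d_*}=d\e^{-d}$. With high probability, and away from the boundaries between the three regions, every eigenvector with $0<|\lambda|<\sqrt{d_*}$ is localized on a polylogarithmic number of vertices, every eigenvector with $\sqrt{d_*}<|\lambda|<1$ is delocalized, and every eigenvector with $|\lambda|>1$ is completely delocalized, in the sense that $\Vert v\Vert_\infty\leq(\log n)^Cn^{-1/2}\Vert v\Vert_2$. Each region contains a positive proportion of the spectrum.

More precisely, we show that the ordered entries of each eigenvector follow a power law with an explicit exponent. This determines all the $\ell^s$ norms up to factors $n^{o(1)}$. The eigenvector estimates use neither a local law nor a bound on small singular values.
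\end{abstract}

\section{Introduction}

Fix $d>1$ and let $A=A_n$ be an $n\times n$ matrix with independent $\mathrm{Bernoulli}(d/n)$ entries. We view it as the adjacency matrix of a random digraph $G$, with an edge $i\to j$ when $A_{ij}=1$. The global behaviour of its eigenvalues is now understood. One eigenvalue is close to $d$ and the others have modulus at most $\sqrt d+o(1)$. This was shown in \cite{BCN}, and Coste \cite{Coste} derived it from the convergence of $\det(I-zA)$. Sah, Sahasrabudhe and Sawhney \cite{SSS} then proved that the empirical spectral distribution converges in probability to a deterministic measure $\mu_d$, and Coste and Zhu \cite{CZ} proved that the support of $\mu_d$ has outer radius $\sqrt d$.

These results do not describe the eigenvectors, a limitation pointed out in \cite[Section 4]{Coste}. The first question about an eigenvector of a disordered operator is whether it is \emph{localized} on a few sites or \emph{delocalized} over the whole system. When both behaviours occur, the boundary between them in the spectrum is called a \emph{mobility edge}. Alt and Timhadjelt \cite{AT} recently proved complete delocalization in the bulk, away from the origin, when $d$ grows at least like $(\log n)^{12/13}$. For fixed $d$, we know of no proof of either behaviour for the nonzero eigenvalues in the bulk.

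\bigskip

In this paper we show that there is a mobility edge for every $d>1$, and we locate it. It is the circle
\[|\lambda|=\sqrt{d_*},\qquad\text{where}\quad d_*\e^{-d_*}=d\e^{-d},\quad d_*<1.\]
Thus the classical duality $d\leftrightarrow d_*$ of branching processes exchanges the edge of the spectrum and the mobility edge. The localized eigenvectors are the ones \emph{inside} the circle.

The value $\sqrt{d_*}$ can be guessed as follows. About $nd_*^\ell$ vertices are the root of a finite tree of ancestors of height $\ell$. The equation $\lambda v_i=\sum_{j:i\to j}v_j$ multiplies $v$ by $1/\lambda$ at each step up such a tree. Hence these trees should contribute to $\Vert v\Vert_2^2$ in proportion to $\sum_\ell(d_*/|\lambda|^2)^\ell$, and the tallest ones should dominate when $|\lambda|^2<d_*$. The main difficulty is to prove that nothing else in the graph, and in particular no resonance in the giant component, makes any eigenvector more concentrated than this.

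\section{Results}

Throughout, $d>1$ is fixed. An \emph{eigenpair} is a pair $(\lambda,v)$ with $Av=\lambda v$ and $v\neq0$. The \emph{mass} of $S\subset[n]$ is $\sum_{i\in S}|v_i|^2/\Vert v\Vert_2^2$. Since $A$ and its transpose have the same law, all the results also hold for left eigenvectors. An event holds with high probability (whp) if its probability tends to $1$ as $n\to\infty$.

\subsection{The mobility edge}

\begin{definition}
Let $q\in(0,1)$ be the extinction probability of a $\mathrm{Poi}(d)$ branching process and let $d_*=dq$. This is the solution in $(0,1)$ of $d_*\e^{-d_*}=d\e^{-d}$. For $\lambda\neq0$ we set
\[\beta(\lambda)=\max\left\{0,\frac{\log|\lambda|}{\log d_*}\right\}.\]
\end{definition}

The exponent $\beta$ vanishes for $|\lambda|\geq1$ and equals $1/2$ for $|\lambda|=\sqrt{d_*}$.

\begin{theorem}[mobility edge]\label{thm:main}
For every $d>1$ and $\kappa>0$ there are $c,C>0$ such that, whp, every eigenpair $(\lambda,v)$ with $\Vert v\Vert_2=1$ satisfies the following.
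\begin{enumerate}[(i)]
\item \emph{Localization.} If $0<|\lambda|\leq\sqrt{d_*}-\kappa$, some set of at most $(\log n)^C$ vertices has mass at least $1-1/\log n$.
\item \emph{Delocalization.} If $\sqrt{d_*}+\kappa\leq|\lambda|\leq1-\kappa$, every set of at most $n^{1-\kappa}$ vertices has mass at most $n^{-c}$. Moreover, $\Vert v\Vert_\infty=n^{\beta(\lambda)-1/2+o(1)}$.
\item \emph{Complete delocalization.} If $|\lambda|\geq1+\kappa$, then $\Vert v\Vert_\infty\leq(\log n)^C/\sqrt n$.
\end{enumerate}
\end{theorem}

For $d=2$ the mobility edge has radius close to $0.64$. For large $d$ its radius is equivalent to $\sqrt d\,\e^{-d/2}$, so the localized phase shrinks to the origin, in agreement with \cite{AT}.

\begin{remark}
The unit circle has to be excluded. For each fixed $\ell$, the graph has an isolated directed $\ell$-cycle with probability bounded away from zero. All the $\ell$-th roots of unity then have an eigenvector supported on $\ell$ vertices. So no open set meeting the unit circle can be added to (ii) or (iii).
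\end{remark}

\subsection{The profile of the eigenvectors}

Let $v_1^*\geq\dots\geq v_n^*$ be the moduli of the entries of $v$ in decreasing order, and let
\[\mathscr D_\kappa=\{\lambda\in\mathbb C:|\lambda|\geq\kappa,\ ||\lambda|-1|\geq\kappa\}.\]
A single formula covers the three phases and the mobility edge itself.

\begin{theorem}[power law]\label{thm:profile}
Let $\kappa,\eps>0$. Whp, for every eigenpair with $\lambda\in\mathscr D_\kappa$ and every $1\leq k\leq n^{1-\eps}$,
\begin{equation}\label{eq:profile}
n^{-\eps}k^{-\beta(\lambda)}\leq\frac{v_k^*}{v_1^*}\leq n^{\eps}k^{-\beta(\lambda)}.
\end{equation}
The upper bound holds for all $k\leq n$. Consequently, for every fixed $s>0$, whp and uniformly over these eigenpairs,
\begin{equation}\label{eq:norms}
\frac{\Vert v\Vert_s}{\Vert v\Vert_\infty}=n^{(1/s-\beta(\lambda))_++o(1)}.
\end{equation}
\end{theorem}

For instance, the inverse participation ratio $\sum_i|v_i|^4$ of a unit eigenvector is $n^{-1+o(1)}$ when $\beta\leq1/4$, it is $n^{4\beta-2+o(1)}$ when $1/4\leq\beta\leq1/2$, and it is $n^{o(1)}$ when $\beta\geq1/2$.

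In the localized phase we can say more. A typical eigenvector lives on a \emph{bounded} number of vertices, and all the eigenvectors live on the same small set.

\begin{theorem}[the localized phase]\label{thm:loc}
Let $\kappa,\eps>0$.
\begin{enumerate}[(i)]
\item There is a constant $K$ such that, for $n$ large, the following holds with probability at least $1-\eps$. Among the eigenvalues with $0<|\lambda|\leq\sqrt{d_*}-\kappa$, counted with algebraic multiplicity, all but at most $\eps n$ have an eigenvector which gives mass at least $1-\eps$ to some set of $K$ vertices.
\item Whp, there is one set of at most $n^\eps$ vertices which has mass at least $1-2/\log n$ for every eigenpair with $\kappa\leq|\lambda|\leq\sqrt{d_*}-\kappa$.
\end{enumerate}
\end{theorem}

\subsection{Two auxiliary results on eigenvalues}

A large eigenspace always contains a vector with a large coordinate. We therefore need the following bound.

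\begin{prop}\label{prop:mult}
Whp, $\dim\ker(A-\lambda)\leq5\log n$ for every $\lambda\neq0$.
\end{prop}

We also check that none of the three phases is empty.

\begin{prop}\label{prop:support}
The function $r\mapsto\mu_d(\{|z|\leq r\})$ is continuous and strictly increasing on $(0,\sqrt d)$.
\end{prop}

Together with \cite{SSS}, this shows that for small $\kappa$ each region of Theorem \ref{thm:main} contains a positive proportion of the eigenvalues. It also shows that the proportion of nonzero eigenvalues left out of that theorem tends to $0$ with $\kappa$.

\subsection*{Plan of the paper}

Section \ref{sec:related} discusses earlier work and Section \ref{sec:facts} collects standard facts. In Section \ref{sec:main} we deduce Theorems \ref{thm:main} and \ref{thm:profile} from two opposite estimates on the ordered entries. Both rely on Proposition \ref{prop:mult}, proved in Section \ref{sec:mult}. The two estimates, and the two parts of Theorem \ref{thm:loc}, are proved in Sections \ref{sec:graft} and \ref{sec:flat}. Section \ref{sec:support} proves Proposition \ref{prop:support} and is independent of the others.

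\section{Related work and comments}\label{sec:related}

\paragraph{Eigenvectors of non-Hermitian matrices.} Complete delocalization for dense matrices with independent entries is due to Rudelson and Vershynin \cite{RV}. For Erd\H{o}s--R\'enyi digraphs with growing degree it is obtained from a local law for the Hermitization of $A-z$; see \cite{AT,HK} and the references therein. For random regular digraphs of large degree, a weak form of delocalization was proved in \cite{LLTTY}. When $d$ is fixed, the papers \cite{BCN,CS} describe the eigenvectors of the outliers. In the physics literature, Metz and Neri \cite{MN} used the cavity method to compute inverse participation ratios for the outlier and at the boundary of the spectrum. Their transition is driven by edge weights or heavy-tailed degrees. For our model they predict delocalization at the boundary for all $d>1$, which agrees with Theorem \ref{thm:main}(iii). We have not found the value $\sqrt{d_*}$ in the literature, even as a prediction.

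\paragraph{Mobility edges.} In the Hermitian setting, mobility edges have been established for Erd\H{o}s--R\'enyi graphs with degree close to logarithmic \cite{ADK}, for L\'evy matrices \cite{ABL}, and for the Anderson model on regular trees and random regular graphs of large degree \cite{AL,LL}. The mechanism here is different. It is an amplification caused by non-normality, and Theorem \ref{thm:loc}(ii) would be impossible for orthogonal eigenvectors. In physics, the accumulation of many eigenvectors on the same few sites is called the non-Hermitian skin effect. It was shown in \cite{HINBY} to produce multifractal eigenvectors on a deterministic Cayley tree.

\paragraph{Origins of the method.} Placing an eigenvector in the kernel of a submatrix, which is independent of the remaining rows, belongs to the geometric approach of \cite{RV,LLTTY}. Our key estimate, Lemma \ref{lem:key}, combines this with an exchangeability bound on leverage scores, as in \cite{CLMMPS}, and with a count of sign patterns. This count replaces the usual net over the spectral parameter, which is why no estimate on small singular values is needed. For Proposition \ref{prop:mult}, following the corank as a random walk goes back to \cite{CTV}. Exposing high-degree vertices last is an idea from \cite{FKSS,SSS}, and the use of rotational symmetry in the initial estimate comes from \cite{SSS}. Section \ref{sec:support} builds on the recursion of \cite{CZ}, where strict monotonicity is left as a question, and on the concavity of the Bethe entropy found by Vontobel \cite{Von}.

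\paragraph{What is not proved.} We do not identify the factors $n^{o(1)}$ in \eqref{eq:profile}, nor the width of the critical window around $\sqrt{d_*}$. We also prove nothing about local eigenvalue statistics. The finite trees that carry the localized eigenvectors have no influence on the nonzero eigenvalues, so we see no reason for these statistics to change at the mobility edge.

\section{Notation and general facts}\label{sec:facts}

We write
\[p=d/n,\qquad L=\log n,\qquad\ell_*=L/\log(1/d_*).\]
When $0<|\lambda|\leq1$ we have $|\lambda|=d_*^{\beta(\lambda)}$ and $|\lambda|^{-\ell_*}=n^{\beta(\lambda)}$. The constants $c,C$ do not depend on $n$, which is always assumed large. For $W\subset[n]$, $A_W$ is the principal submatrix indexed by $W$. We use four standard facts.

\begin{enumerate}[(F1)]
\item A family of $m$ real polynomials of degree at most $D$ in $k$ real variables, with $m\geq k\geq2$, realizes at most $(50Dm)^k$ sign vectors in $\{-,0,+\}^m$. See \cite[Theorem 6.2.1]{Mat}.

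\item Whp, $G$ has at most $2dn$ edges and all its out-degrees are at most $L$. For each fixed $\ell$, whp the underlying multigraph has at most $L$ cycles of length at most $\ell$, loops and double edges included.

\item Let $R=O(\log L)$ and $b=\lceil L^2d^R\rceil$. Run a breadth-first search from a vertex $o$, reading the rows of the vertices at distance less than $R$ from $o$. Whp, for every $o$, the search finds at most $b$ vertices and at most one edge outside the search tree. Indeed, the generations are dominated by those of a branching process $(Z_k)$ with $\EE\exp(cZ_k/d^k)\leq2$. Moreover, the probability of finding two such edges before the number of vertices exceeds $b$ is at most $(b^2p)^2=o(1/n)$.

\item A $\mathrm{Poi}(d)$ Galton--Watson tree has height exactly $\ell$ with probability between $cd_*^\ell$ and $Cd_*^\ell$. It is finite with more than $u$ vertices with probability at most $C\e^{-cu}$. This holds because, conditionally on extinction, it is a subcritical $\mathrm{Poi}(d_*)$ tree; see \cite[Chapter I]{AN}.
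\end{enumerate}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:profile}}\label{sec:main}

The first estimate says that the ordered entries decay at least as fast as $k^{-\beta}$.

\begin{prop}\label{prop:decay}
Whp, for every eigenpair with $\lambda\neq0$ and all $1\leq j\leq k\leq n$,
\begin{equation}\label{eq:decay}
v_k^*\leq2\left(\frac{jL^{21}}{k}\right)^{\beta(\lambda)}v_j^*.
\end{equation}
\end{prop}

The second one says that the total decay is not larger.

\begin{prop}\label{prop:flat}
Let $\kappa>0$ and $\eps\in(0,1)$. Whp, for every eigenpair with $\lambda\in\mathscr D_\kappa$,
\begin{equation}\label{eq:flat}
v_1^*\leq n^{\beta(\lambda)+\eps}\,v^*_{\lceil n^{1-\eps}\rceil}.
\end{equation}
If $|\lambda|\geq1+\kappa$, then also $\Vert v\Vert_\infty\leq L^Cn^{-1/2}\Vert v\Vert_2$, with $C=C(d,\kappa)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
The exponent $\beta=\beta(\lambda)$ is bounded on $\mathscr D_\kappa$. The upper bound in \eqref{eq:profile} is \eqref{eq:decay} with $j=1$. For the lower bound, let $k\leq k_0=\lceil n^{1-\eps'}\rceil$. By \eqref{eq:decay}, and then \eqref{eq:flat} with $\eps'$ in place of $\eps$,
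\[v_k^*\geq\frac12\left(\frac{k_0}{kL^{21}}\right)^\beta v^*_{k_0}\geq k^{-\beta}n^{-\eps'(1+\beta)-o(1)}v_1^*.\]
It is enough to take $\eps'$ small. Summing the $s$-th powers of \eqref{eq:profile} and letting $\eps\to0$ gives \eqref{eq:norms}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In case (i) we have $\beta(\lambda)\geq\beta_0$ for a constant $\beta_0>1/2$. For $K\geq L^{21}$, \eqref{eq:decay} gives
\[\sum_{k>K}(v_k^*)^2\leq CL^{42\beta_0}K^{1-2\beta_0}.\]
This is at most $1/L$ when $K$ is a large enough power of $L$.

In case (ii) we have $\beta(\lambda)\leq1/2-c$. The value of $\Vert v\Vert_\infty$ is given by \eqref{eq:norms} with $s=2$. By \eqref{eq:profile}, the mass of a set of at most $n^{1-\kappa}$ vertices is at most
\[n^{2\beta-1+o(1)}\sum_{k\leq n^{1-\kappa}}k^{-2\beta}\leq n^{-\kappa(1-2\beta)+o(1)}.\]
Case (iii) is contained in Proposition \ref{prop:flat}.
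\end{proof}

\section{Proof of Proposition \ref{prop:mult}}\label{sec:mult}

We first show that the multiplicities are $o(n)$ in all principal submatrices. We then add a linear number of vertices of large degree, each of which tends to lower every large multiplicity.

\subsection{Two preliminary estimates}

\begin{lemma}\label{lem:apriori}
For every $\eps>0$, whp $\dim\ker(A_W-\lambda)\leq\eps n$ for all $W\subset[n]$ and all $\lambda\neq0$.
\end{lemma}

\begin{proof}
A nonzero eigenvalue of $A_W$ is an algebraic integer. Its Galois conjugates have the same geometric multiplicity, and one of them has modulus at least $1$. So we may assume $|\lambda|\geq1$.

Fix a large $D$. Let $\tilde A$ be obtained from $A_W$ by erasing the edges at vertices whose total degree in $G$ exceeds $D$. By (F2), $\mathrm{rank}(A_W-\tilde A)\leq8dn/D$. Let $m=\dim\ker(\tilde A-\lambda)$. Since $\Vert\tilde A\Vert\leq D$, we have $m=0$ unless $|\lambda|\leq D$, which we now assume. For $\eta\in(0,1)$, put
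\[\phi(z)=\log\det\big((\tilde A-z)^*(\tilde A-z)+\eta\big).\]
Choose a polynomial $P$ with $|P(x)-\log(x+\eta)|\leq1$ on $[0,4D^2]$. Suppose that the undirected ball of radius $2\deg P$ around $i$, in the graph of $\tilde A$, is a tree. Then the $(i,i)$ entry of $P((\tilde A-z)^*(\tilde A-z))$ depends on $z$ only through $|z|$, because a closed walk in a tree makes as many forward steps as backward steps. By (F2) and the bound on the degrees, this applies to all but $o(n)$ vertices, uniformly in $W$. Hence $\phi(\lambda)\geq\phi(z)-3n$ whenever $|z|=|\lambda|$.

The monic polynomial $\det(z-\tilde A)$ has modulus at least $1$ at some point of this circle, and $\phi\geq0$ at that point. Therefore
\[-3n\leq\phi(\lambda)\leq m\log\eta+n\log(4D^2+1).\]
We conclude by choosing first $D$ large and then $\eta$ small.
\end{proof}

Since $d\e^{1-d}<1$, we can fix $\gamma\in(0,1/4d)$ such that
\[\rho:=\e d\exp\big(-d(1-3\gamma)(1-2\gamma d)\big)<1.\]
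Let $H=\{1,\dots,\lfloor\gamma n\rfloor\}$. We call a set $W\supset H^c$ \emph{regular} if the following holds: for every $\lambda\neq0$ with $\dim\ker(A_W-\lambda)\geq L$, the matrix $A_W-\lambda$ has a right null vector and a left null vector, each with at least $\gamma n$ nonzero coordinates in $H^c$.

\begin{lemma}\label{lem:regular}
Whp, every $W\supset H^c$ is regular.
\end{lemma}

\begin{proof}
A generic right null vector has a support $U$ of size $u\geq L$. Since $\lambda\neq0$, each $i\in U$ has an out-neighbour in $U$. Moreover, no $i\notin U\cup H$ has exactly one out-neighbour in $U$. For $u\leq2\gamma n$, the expected number of sets of size $u$ with these two properties is at most
\[\binom nu(up)^u\big(1-up(1-p)^{u-1}\big)^{(1-3\gamma)n}\leq\rho^u.\]
The sum over $u\geq L$ tends to $0$. So whp all such supports have more than $2\gamma n$ elements, of which at least $\gamma n$ are in $H^c$. Left null vectors are treated by transposition.
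\end{proof}

\subsection{Adding the hubs}

Let $\nu$ be the law of the random vector $\xi\in\{0,1\}^{H^c}$ defined as follows. We choose a uniform $K$-subset of $H^c$, put independent fair bits on it, and put zeros elsewhere. If $u$ has at least $\gamma n$ nonzero coordinates in $H^c$, the subset contains at least $\gamma K/2$ of them with probability $1-O(1/K)$. The Erd\H{o}s--Littlewood--Offord inequality \cite{Erdos} then gives $\PP(\sum_j\xi_ju_j=0)=O(K^{-1/2})$. We fix $K$ so that this probability is at most $1/20$ for all such $u$.

Reveal $A_H$. Whp, at least $c_1n$ vertices of $H$ have no edge to or from $H$, loops included. Consider the row and the column of such a vertex, restricted to $H^c$. Their joint law is at least $c_2\,\nu\otimes\nu$ for a constant $c_2>0$. Indeed, both laws are uniform given the numbers of ones, and a Bernoulli vector has any given number of ones in $\{0,\dots,K\}$ with probability bounded below. We can therefore sample this pair by first tossing a coin of bias $c_2$ and using the law $\nu\otimes\nu$ in case of success. The vertex is then called a \emph{hub}. Whp there are $N\geq c_3n$ hubs.

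Let $W_0$ be the set of all the other vertices, and add the hubs one at a time to get $W_0\subset\dots\subset W_N=[n]$. Let $\mathscr F_s$ be generated by $A_H$, the coins and $A_{W_s}$. Set
\[m_s(\lambda)=\dim\ker(A_{W_s}-\lambda),\qquad\Psi_s=\sum_\lambda2^{m_s(\lambda)},\]
where the sum is over the distinct nonzero eigenvalues of $A_{W_s}$.

We always have $m_{s+1}(\lambda)\leq m_s(\lambda)+1$. If the new row is outside the row space of $A_{W_s}-\lambda$ and the new column is outside its column space, the rank increases by $2$, and $m_{s+1}(\lambda)=m_s(\lambda)-1$. When $W_s$ is regular and $m_s(\lambda)\geq L$, this has conditional probability at least $0.9$, so that
\[\EE[2^{m_{s+1}(\lambda)}\mid\mathscr F_s]\leq0.65\cdot2^{m_s(\lambda)}.\]
The values of $\lambda$ with $m_s(\lambda)<L$, including the new eigenvalues, contribute at most $n2^{L+1}\leq2n^2$ to $\Psi_{s+1}$. Let $\chi_s$ be the indicator that $W_0,\dots,W_s$ are regular. We obtain
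\[\EE[\chi_{s+1}\Psi_{s+1}\mid\mathscr F_s]\leq0.65\,\chi_s\Psi_s+2n^2,\qquad\text{hence}\qquad\EE[\chi_N\Psi_N\mid\mathscr F_0]\leq0.65^N\Psi_0+6n^2.\]
By Lemma \ref{lem:apriori} with $\eps$ small compared with $c_3$, whp $0.65^N\Psi_0\leq1$. By Lemma \ref{lem:regular}, whp $\chi_N=1$. Markov's inequality gives $\Psi_N\leq n^3$ whp, and then every $m_N(\lambda)$ is at most $3\log_2n\leq5L$. \qed

\section{Proof of Proposition \ref{prop:decay} and Theorem \ref{thm:loc}(i)}\label{sec:graft}

The proof is a switching argument. Suppose that an eigenvector has many large entries. There are then many ways to attach tall trees to them. This produces even larger entries, from which the operation can be undone in only a few ways. So the original graph was unlikely.

\subsection{Twigs and grafts}

The \emph{past} $\past(a)$ of a vertex $a$ is the set of vertices from which $a$ can be reached, including $a$.

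\begin{definition}
A vertex $a$ is an \emph{$\ell$-root} if the graph induced on $\past(a)$ is a tree oriented towards $a$, of height exactly $\ell$ and with at most $\ell^2$ vertices. Its \emph{tip} is the first vertex of $\past(a)$ at distance $\ell$ from $a$. An \emph{$\ell$-twig} is an $\ell$-root with no outgoing edge. A twig is \emph{$s$-clean} if its past meets the past of at most $s$ $\ell$-roots, itself included.
\end{definition}

\begin{lemma}\label{lem:twigs}
There are constants $c,C,\ell_0$ such that, for $\ell_0\leq\ell\leq\ell_*$ and $s\geq1$,
\[\PP\big(\text{there are fewer than }cnd_*^\ell\text{ $s$-clean $\ell$-twigs}\big)\leq C\ell^4\Big(\frac1s+\frac1{nd_*^\ell}\Big).\]
\end{lemma}

\begin{proof}
Let $X$ be the number of $\ell$-twigs. Let $Y$ be the number of pairs $(a,a')$ where $a$ is an $\ell$-twig, $a'$ is an $\ell$-root and their pasts meet.

Let $\tau$ be a labelled tree of height $\ell$, rooted at $a$, with $u\leq\ell^2$ vertices. The event that $a$ is a twig with past $\tau$ prescribes the columns indexed by $\tau$ and the row $a$. Its probability is $(1+o(1))p^{u-1}\e^{-du}\e^{-d}$. Summing over $\tau$, we find that $\EE X/n$ is $(1+o(1))\e^{-d}$ times the probability that a $\mathrm{Poi}(d)$ tree has height $\ell$ and at most $\ell^2$ vertices. By (F4), $\EE X\geq4cnd_*^\ell$ for some $c>0$, if $\ell_0$ is large.

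Condition on the event above. An $\ell$-root $a'\neq a$ lies outside $\tau$. If its past meets $\tau$, then its past in $G\setminus\tau$ has at most $\ell^2$ vertices and receives an edge from $\tau$. Given $G\setminus\tau$, this has probability at most $\ell^4p$. Hence $\EE Y\leq(1+d\ell^4)\EE X$.

The events associated with two disjoint trees share at most $2\ell^2$ prescribed entries, all equal to zero. Therefore $\EE X^2\leq\EE Y+(1-p)^{-2\ell^2}(\EE X)^2$, which gives $\mathrm{Var}(X)\leq C\ell^4\EE X$. At least $X-Y/s$ twigs are $s$-clean. We conclude by applying Chebyshev's inequality to $\{X<\EE X/2\}$ and Markov's inequality to $\{Y/s>\EE X/4\}$.
\end{proof}

The \emph{core} $\mathscr C$ is the set of vertices whose past contains a directed cycle. No edge leaves the core and its complement is acyclic. So $A$ and $A_{\mathscr C}$ have the same nonzero eigenvalues, with the same algebraic multiplicities. For such an eigenvalue, restriction to $\mathscr C$ is a bijection between the two eigenspaces.

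Let $a_1,\dots,a_J$ be $s$-clean $\ell$-twigs with disjoint pasts, and let $i_1,\dots,i_J$ be vertices outside the union of these pasts. The corresponding \emph{graft} adds the $J$ edges $a_t\to i_t$. We call $A'$ the new matrix. Its probability is at least $p^J$ times that of $A$.

\begin{lemma}\label{lem:graft}
\begin{enumerate}[(a)]
\item The graft changes neither $\mathscr C$ nor $A_{\mathscr C}$. Let $Av=\lambda v$ with $\lambda\neq0$. The eigenvector $v'$ of $A'$ which agrees with $v$ on $\mathscr C$ is given by
\[v'_x=v_x+\lambda^{-1-\mathrm{dist}(x,a_t)}v_{i_t}\quad\text{if }x\in\past(a_t),\qquad v'_x=v_x\quad\text{otherwise}.\]
\item Given $A'$ and a set consisting of one vertex from each $\past(a_t)$, there are at most $s^J$ possibilities for the set of added edges.
\end{enumerate}
\end{lemma}

\begin{proof}
No edge of $A'$ enters $\past(a_t)$ from outside. So $a_t$ has the same past in $A'$, the new edges lie on no cycle, and no cycle leads to them. This proves the first sentence of (a). The identity $A'v'=\lambda v'$ is checked row by row: each $x\in\past(a_t)\setminus\{a_t\}$ has exactly one out-neighbour in $\past(a_t)$, which is one step closer to $a_t$, and no other vertex has one.

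For (b), note that no walk of length $\ell+1$ ends at an $\ell$-root. So the past of an $\ell$-root of $A'$ contains no $i_t$, and this vertex is an $\ell$-root of $A$ with the same past. Hence each given vertex lies in the past of at most $s$ $\ell$-roots of $A'$. One of them is $a_t$, whose only outgoing edge is $a_t\to i_t$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:decay}}

Call $(\ell,j,k)$ \emph{admissible} if $\ell\geq\ell_0$, $1\leq j\leq k\leq n$ and $kd_*^\ell\geq jL^{20}$. This forces $\ell\leq\ell_*$. We show that whp, for all admissible triples and all eigenpairs with $\lambda\neq0$,
\begin{equation}\label{eq:triple}
v_k^*\leq2|\lambda|^{\ell+1}v_j^*.
\end{equation}
This is enough. Indeed, \eqref{eq:decay} is trivial if $|\lambda|\geq1$ or $k\leq jL^{21}$. Otherwise we take the largest admissible $\ell$, for which $|\lambda|^{\ell+1}=d_*^{\beta(\ell+1)}\leq(jL^{20}/k)^\beta$.

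Let $s=L^6$ and $M_\ell=nd_*^\ell/L^7$. Let $\Omega$ be the event that the conclusion of Proposition \ref{prop:mult} holds and that, for each $\ell\geq\ell_0$ with $nd_*^\ell\geq L^{20}$, there are at least $2M_\ell$ $s$-clean $\ell$-twigs with disjoint pasts. By Lemma \ref{lem:twigs} and a greedy selection, $\Omega$ holds whp.

Fix an admissible triple and set $J=j\lceil L^3\rceil$. Let $\Omega'$ be the set of matrices in $\Omega$ with an eigenpair violating \eqref{eq:triple}. Choose one such eigenpair for each of them.

\emph{Number of grafts.} Let $A\in\Omega'$. Among the disjoint twigs, discard those whose past contains a vertex with $|v_x|>v_j^*$. Fewer than $j$ are discarded, so at least $M_\ell\geq J$ remain. Choose $J$ of them. For each one, choose a target among the $k$ largest coordinates of $v$, outside the chosen pasts. Since $J\ell^2\leq k/2$, this gives at least $(M_\ell k/2J)^J$ different grafts.

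\emph{Number of preimages.} After such a graft, each of the $J$ tips $x$ satisfies
\[|v'_x|\geq|\lambda|^{-\ell-1}v_k^*-v_j^*>v_j^*.\]
So the tips belong to the set $Z=\{x:|v'_x|>v_j^*\}$, which has at most $j+J\ell^2\leq2J\ell^2$ elements. This set has the form $\{x:|w_x|^2>y\}$, where $y$ is real and $w$ lies in an eigenspace of $A'$ of dimension at most $5L$. Given $A'$, (F1) leaves at most $n(100n)^{10L+1}\leq\e^J$ possibilities for $Z$. By Lemma \ref{lem:graft}(b), a given matrix $A'$ is therefore obtained at most
\[\e^J\binom{2J\ell^2}{J}s^J\leq(CL^8)^J\]
times.

Summing the probabilities of the matrices $A'$ over all these grafts gives
\[\PP(\Omega')\Big(\frac{M_\ell kp}{2J}\Big)^J\leq(CL^8)^J.\]
By admissibility, $M_\ell kp/2J\geq L^{10}/4$. Hence $\PP(\Omega')\leq\e^{-L^3}$, and a union bound over at most $n^3$ triples ends the proof. \qed

\subsection{Proof of Theorem \ref{thm:loc}(i)}

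For every possible value of $(\mathscr C,A_{\mathscr C})$ and every nonzero eigenvalue $\lambda$, fix an eigenvector of $A_{\mathscr C}$. Let $v^\lambda$ be its extension to an eigenvector of $A$. By Lemma \ref{lem:graft}(a), a graft sends the chosen eigenvector of $A$ to the chosen eigenvector of $A'$. Below, sums over $\lambda$ run over the eigenvalues with $0<|\lambda|\leq r_0:=\sqrt{d_*}-\kappa$, with algebraic multiplicity. Put
\[N_\ell(\lambda)=\#\{i:|v^\lambda_i|>2|\lambda|^{\ell+1}\Vert v^\lambda\Vert_\infty\}.\]
Fix $\ell_1\geq\ell_0$. Let $\Omega$ be the event that the conclusion of Proposition \ref{prop:decay} holds and that there are at least $cnd_*^\ell$ $\ell^6$-clean $\ell$-twigs for each $\ell_1\leq\ell\leq\sqrt L$. By Lemma \ref{lem:twigs}, $\PP(\Omega^c)\leq C/\ell_1+o(1)$. We claim that
\begin{equation}\label{eq:Nl}
\EE\Big[\one_\Omega\sum_\lambda N_\ell(\lambda)\Big]\leq Cn\,\ell^{42}d_*^{-\ell}\qquad\text{for all }\ell\geq\ell_1.
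\end{equation}

For $\ell>\sqrt L$ this holds because \eqref{eq:decay} gives $N_\ell(\lambda)\leq L^{21}d_*^{-\ell-1}$. For $\ell\leq\sqrt L$, we graft a single $\ell^6$-clean twig $a$ on a vertex counted by $N_\ell(\lambda)$. A vertex lies in the past of at most $\ell^6$ such twigs, so on $\Omega$ there are at least $N_\ell(\lambda)cnd_*^\ell/2$ possible grafts. The new eigenvector has modulus larger than $\Vert v^\lambda\Vert_\infty$ at the tip, so its maximum is attained only in $\past(a)$. Thus $(A',\lambda)$ determines a vertex of $\past(a)$, and by Lemma \ref{lem:graft}(b) it is obtained at most $\ell^6$ times. Therefore
\[p\cdot\frac{cnd_*^\ell}{2}\cdot\EE\Big[\one_\Omega\sum_\lambda N_\ell(\lambda)\Big]\leq n\ell^6,\]
which proves \eqref{eq:Nl}.

The mass of $v^\lambda$ outside its $N_{\ell_1}(\lambda)$ largest coordinates is at most $\omega(\lambda)=4\sum_{\ell>\ell_1}r_0^{2\ell}N_\ell(\lambda)$. Since $r_0^2<d_*$, we can choose $\ell_1$ such that $\PP(\Omega^c)\leq\eps/3$ and $\EE[\one_\Omega\sum_\lambda\omega(\lambda)]\leq\eps^3n/6$. We then choose $K$ such that $\EE[\one_\Omega\sum_\lambda N_{\ell_1}(\lambda)]\leq K\eps^2n/6$. By Markov's inequality, with probability at least $1-\eps$, at most $\eps n/2$ eigenvalues have $\omega(\lambda)>\eps$ and at most $\eps n/2$ have $N_{\ell_1}(\lambda)>K$. \qed

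\section{Proof of Proposition \ref{prop:flat} and Theorem \ref{thm:loc}(ii)}\label{sec:flat}

\subsection{Unexposed edges rarely point to large entries}

Given an integer $\sigma\geq1$, we set
\begin{equation}\label{eq:theta}
k_\sigma=\Big\lceil\frac n{4\sigma}\Big\rceil,\qquad\theta(v)=\sqrt\sigma\,v^*_{k_\sigma}\leq\frac{2\sigma}{\sqrt n}\Vert v\Vert_2.
\end{equation}
A vertex $j$ is \emph{large} for $v$ if $|v_j|>\theta(v)$. Large vertices have density less than $1/\sigma$, so an edge independent of $v$ would rarely point to one. The next lemma shows that this remains true for all the eigenvectors at once, although they depend on the edges.

\begin{lemma}\label{lem:key}
Let $b,r,\sigma$ be positive integers, let $B\subset[n]$ with $|B|\leq b$, and let $E\subset B\times[n]$. Fix the entries of $A$ outside $E$ arbitrarily, and let those in $E$ be independent $\mathrm{Bernoulli}(p)$ variables. Let $\mathscr E$ be the event that there is an eigenpair $(\lambda,v)$, with $\dim\ker(A-\lambda)\leq b$, such that at least $r$ edges in $E$ end at a vertex which is large for $v$. Then, for $n$ larger than an absolute constant,
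\[\PP(\mathscr E)\leq2n^7\Big(\frac{16db^2}{\sigma}\Big)^r.\]
\end{lemma}

\begin{proof}
Let $M(z)$ be the matrix $A-z$ with the rows in $B$ removed. It is deterministic. Let $S=(j_1,\dots,j_\sigma)$ be independent uniform vertices, independent of $A$. Set $Q_0(u)=\sum_{t=1}^\sigma|u_{j_t}|^2$ and
\[\Bad_S(z)=\{j\in[n]:|u_j|^2>Q_0(u)\text{ for some }u\in\ker M(z)\}.\]

\emph{Step 1: the set $\Bad_S(z)$ is small on average.} Fix $z$ and add one more uniform vertex $j_0$. Let $\Pi$ be the orthogonal projection of $\mathbb C^{\sigma+1}$ onto $\{(u_{j_0},\dots,u_{j_\sigma}):u\in\ker M(z)\}$. If $j_0\in\Bad_S(z)$, then $\Pi_{00}>1/2$. By exchangeability, $\EE\Pi_{00}=\EE[\mathrm{tr}\,\Pi]/(\sigma+1)$. Consequently,
\begin{equation}\label{eq:lev}
\EE|\Bad_S(z)|\leq\frac{2n}{\sigma}\dim\ker M(z).
\end{equation}

\emph{Step 2: for fixed $S$, the set $\Bad_S(z)$ takes at most $n^7$ values as $z$ ranges over $\mathbb C$.} For $j\in[n]$, let $Q_j(u)=Q_0(u)-|u_j|^2$. We identify these Hermitian forms with their matrices and define
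\[H_j(z)=\begin{pmatrix}Q_j&M(z)^*\\M(z)&0\end{pmatrix},\qquad0\leq j\leq n.\]
Write $n_-$ for the number of negative eigenvalues. The classical inertia formula for bordered matrices reads
\[n_-(H_j(z))=\mathrm{rank}\,M(z)+n_-\big(Q_j|_{\ker M(z)}\big).\]
To see it, consider the block of $H_j$ on $(\ker M)^\perp\oplus\mathrm{Im}\,M$. It is invertible, it has $\mathrm{rank}\,M$ negative eigenvalues, and its inverse has a zero upper-left corner. The Schur complement is thus $Q_j|_{\ker M}$, padded with zeros.

Since $Q_0\geq0$, it follows that $j\in\Bad_S(z)$ if and only if $n_-(H_j(z))>n_-(H_0(z))$. Descartes' rule is exact for real-rooted polynomials, so $n_-(H_j(z))$ is determined by the signs of the coefficients of the characteristic polynomial of $H_j(z)$. In total these are at most $2n(n+1)$ real polynomials of degree at most $2n$ in $(\mathrm{Re}\,z,\mathrm{Im}\,z)$. By (F1) they realize $O(n^6)$ sign vectors.

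\emph{Step 3: union bound.} Let $\mathscr E'$ be the event that, for some $z$, the set $\Bad_S(z)$ has at most $16bn/\sigma$ elements and receives at least $r$ edges in $E$. For a fixed set of that size, at most $16b^2n/\sigma$ positions of $E$ end in it. By Step 2,
\[\PP(\mathscr E')\leq n^7(16db^2/\sigma)^r.\]

Now fix $A\in\mathscr E$ and a corresponding eigenpair. We have $v\in\ker M(\lambda)$ and $\dim\ker M(\lambda)\leq2b$. By \eqref{eq:lev}, $|\Bad_S(\lambda)|\leq16bn/\sigma$ with probability at least $3/4$ over $S$. Fewer than $n/4\sigma$ vertices satisfy $|v_j|>v^*_{k_\sigma}$, so $S$ avoids them with probability at least $3/4$. In that case $Q_0(v)\leq\theta(v)^2$, and every large vertex is in $\Bad_S(\lambda)$. Hence $\PP(\mathscr E'\mid A)\geq1/2$ on $\mathscr E$, and $\PP(\mathscr E)\leq2\PP(\mathscr E')$.
\end{proof}

\subsection{Outside the unit circle}

Let $R=\lceil2\log L/\log(1+\kappa)\rceil$ and let $b$ be as in (F3). Take $r=\lceil9L\rceil$ and $\sigma=\lceil16\e db^2\rceil$. Both $b$ and $\sigma$ are at most $L^C$.

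For a vertex $o$, run the search of (F3) and let $B$ be the set of vertices at distance exactly $R$ from $o$. Their rows have not been read. When $|B|\leq b$, Lemma \ref{lem:key} applies conditionally with $E=B\times[n]$ and gives a probability at most $2n^{-2}$. Take a union bound over $o$ and use Proposition \ref{prop:mult}. We find that whp, for every $o$ and every eigenpair with $\lambda\neq0$, fewer than $r$ edges from $B$ end at large vertices.

Let $|\lambda|\geq1+\kappa$ and choose $o$ with $|v_o|=\Vert v\Vert_\infty$. Summing the eigenvalue equation over each generation of the search gives
\[v_o=\lambda^{-R-1}\sum_{i\in B}\sum_{j:i\to j}v_j+\lambda^{-h-1}v_y.\]
The last term is present only if there is an edge $x\to y$ outside the search tree, and $h\geq0$ is then the generation of $x$. Since $|\lambda|^R\geq L^2$ and the out-degrees are at most $L$,
\[\Vert v\Vert_\infty\leq\frac{r\Vert v\Vert_\infty+bL\theta(v)}{L^2}+\frac{\Vert v\Vert_\infty}{1+\kappa}.\]
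For large $n$ this gives $\Vert v\Vert_\infty\leq b\,\theta(v)$. By \eqref{eq:theta}, both statements of Proposition \ref{prop:flat} follow for $|\lambda|\geq1+\kappa$.

\subsection{Inside the unit circle: thin trees}

For $|\lambda|<1$, the eigenvalue equation contracts when it is read backwards. We will see that very large entries can then only occur along trees which have few leaves and which are reached by few long paths. Such trees are rare, and this is how $d_*$ enters.

Fix a small $\delta>0$ and set
\[\sigma=\lceil n^\delta\rceil,\qquad m_0=\lceil(1+\delta)\ell_*\rceil,\qquad h=\lceil L^2\rceil,\qquad w=\lceil L\rceil,\qquad b=\lceil L^5\rceil.\]
An \emph{out-tree} is a rooted tree on a subset of $[n]$, with edges oriented away from the root. It is \emph{present} if its edges belong to $G$. We only consider out-trees with at most $m_0$ vertices. The expected number of present ones is at most
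\[\sum_{m\leq m_0}\binom nmm^{m-1}p^{m-1}\leq m_0n(\e d)^{m_0}\leq n^{C_1}.\]
We fix an integer $r>(C_1+8)/\delta$.

\paragraph{The backward exploration.} Let $T$ be an out-tree. Initially only its vertices are \emph{seen}. We treat the vertices $x\in T$ in increasing order, and generation $0$ of $x$ is $\{x\}$. Given generation $l<h$, we take its vertices $y$ in turn and read, one by one, the entries $A_{ky}$ with $k$ unseen. When $A_{ky}=1$, the vertex $k$ becomes seen and joins generation $l+1$, with \emph{parent} $y$. We close generation $l+1$ when it has $w$ vertices or when nothing is left to read. The vertex $x$ is \emph{deep} if its generation $h$ is nonempty.

This exploration sees at most $m_0(1+hw)\leq b$ vertices, and it never reads the rows indexed by $T$. Moreover, given the searches from the earlier vertices of $T$,
\begin{equation}\label{eq:deep}
\PP(x\text{ is not deep})\leq q+o(1),
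\end{equation}
uniformly. Indeed, up to an error $O(b^2/n)$ in total variation, the search from $x$ is a $\mathrm{Poi}(d)$ branching process in which each generation is cut down to at most $w$ individuals. Suppose that it dies by time $h$. Either no cut occurred, and the uncut process dies; this has probability at most $q$. Or the $w$ individuals kept at the last cut all have finite progeny; this has probability at most $hq^w=o(1)$.

Let $B(T)$ be the set of seen vertices. Let $E(T)$ be the set of positions in $B(T)\times[n]$ which were not read and are not edges of $T$. Given that $T$ is present and given the exploration, the entries in $E(T)$ are $\mathrm{Bernoulli}(p)$, independent of each other and of the rest. We apply Lemma \ref{lem:key}, sum over $T$ and use Proposition \ref{prop:mult}. By the choice of $r$, the following holds whp:
\begin{equation}\label{eq:few}
\begin{gathered}
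\text{for every present out-tree $T$ and every eigenpair with $\lambda\neq0$,}\\
\text{fewer than $r$ edges in $E(T)$ end at large vertices.}
\end{gathered}
\end{equation}

\begin{definition}
A present out-tree is \emph{thin} if it has at most $r$ leaves and at most $r$ deep vertices. We write $m(o)$ for the largest number of vertices of a thin tree rooted at $o$.
\end{definition}

\begin{lemma}\label{lem:thin}
Whp, the following holds.
\begin{enumerate}[(a)]
\item No thin tree has $m_0$ vertices.
\item The vertices of a thin tree span at most one edge of $G$ besides those of the tree.
\item At most $n^{6\delta}$ vertices $o$ satisfy $m(o)\geq(1-5\delta)\ell_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $m^{2r}$ plane trees with $m$ vertices and at most $r$ leaves, because the contour of such a tree has at most $2r$ monotone runs. Each has at most $n^m$ labellings, and each labelling is present with probability $p^{m-1}$. Independently, by \eqref{eq:deep}, it has at most $r$ deep vertices with probability at most $m^r(q+o(1))^{m-r}$. So the expected number of thin trees with $m$ vertices is at most
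\[Cn\,m^{3r}(d_*+o(1))^m.\]
This is $n^{-\delta+o(1)}$ for $m=m_0$, and its sum over $m\geq(1-5\delta)\ell_*$ is $n^{5\delta+o(1)}$. This proves (a) and (c). The rows indexed by $T$ are not read, so requiring two more edges multiplies the bound by at most $(m^2p)^2$. The sum over $m$ is then $O(1/n)$, which proves (b).
\end{proof}

\subsection{Inside the unit circle: a pointwise bound}

\begin{lemma}\label{lem:pointwise}
Whp, for every eigenpair with $\kappa\leq|\lambda|\leq1-\kappa$ and every vertex $o$,
\[|v_o|\leq n^\delta|\lambda|^{-m(o)}v^*_{k_\sigma}.\]
\end{lemma}

\begin{proof}
We assume (F2), \eqref{eq:few} and the conclusions of Lemma \ref{lem:thin}. The rest of the proof is deterministic. Write $\theta=\theta(v)$, and call a vertex $x$ \emph{huge} if
\[|v_x|>\theta':=L\theta/\kappa+(1-\kappa)^h\Vert v\Vert_\infty.\]
Huge vertices are large.

\emph{Step 1: a present out-tree $T$ made of huge vertices is thin.} We may assume that $T$ has at least two vertices. Removing its leaves gives an out-tree $T'$, and the edges towards these leaves are in $E(T')$. By \eqref{eq:few} there are fewer than $r$ leaves.

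Now let $x\in T$ be deep. Following parents from generation $h$ gives a path $k_h\to\dots\to k_1\to k_0=x$. For $l\geq1$, all the edges leaving $k_l$ are in $E(T)$, except $k_l\to k_{l-1}$. Suppose that none of these edges of $E(T)$ ends at a large vertex. The eigenvalue equation at $k_l$ then gives
\[|v_{k_{l-1}}|\leq(1-\kappa)|v_{k_l}|+L\theta,\qquad1\leq l\leq h.\]
Iterating, we get $|v_x|\leq\theta'$, a contradiction. So each deep vertex provides an edge of $E(T)$ ending at a large vertex. These edges are distinct because the searches are disjoint. By \eqref{eq:few} there are fewer than $r$ deep vertices.

\emph{Step 2: solving the equation on the huge vertices.} Let $o$ be huge and let $U$ be the set of vertices reachable from $o$ through huge vertices. If $|U|\geq m_0$, then $U$ contains a present out-tree with $m_0$ vertices, which contradicts Step 1 and Lemma \ref{lem:thin}(a). So $U$ is spanned by a thin tree rooted at $o$, and $m:=|U|\leq m(o)$. By Lemma \ref{lem:thin}(b), the graph induced on $U$ is a tree with at most one additional edge. It has at most one directed cycle, and at most two simple paths between any two vertices.

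Hence $\det(\lambda-A_U)$ is either $\lambda^m$ or $\lambda^{m-l}(\lambda^l-1)$ for some $l\geq1$, and its modulus is at least $\kappa|\lambda|^m$. For the same reason, all the principal minors of $\lambda-A_U$ have modulus at most $2$. Cramer's rule, written as a sum over the simple paths $\pi$ from $o$ to $j$, gives
\[\big|(\lambda-A_U)^{-1}_{oj}\big|=\Big|\sum_{\pi}\frac{\det(\lambda-A_{U\setminus\pi})}{\det(\lambda-A_U)}\Big|\leq\frac4{\kappa|\lambda|^m}.\]
The edges leaving $U$ end at vertices which are not huge. So the entries of $(\lambda-A_U)v|_U$ have modulus at most $L\theta'$. Since $m=O(L)$, we obtain
\begin{equation}\label{eq:vo}
|v_o|\leq L^3|\lambda|^{-m(o)}\theta'.
\end{equation}
This inequality is trivially true when $o$ is not huge.

\emph{Step 3: conclusion.} By \eqref{eq:vo} and $|\lambda|\geq\kappa$, we have $\Vert v\Vert_\infty\leq n^C\theta'$. As $h\geq L^2$, this implies $(1-\kappa)^h\Vert v\Vert_\infty\leq\theta'/2$, and so $\theta'\leq2L\theta/\kappa$. We insert this bound and $\theta=\sqrt\sigma\,v^*_{k_\sigma}$ in \eqref{eq:vo}.
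\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:flat}]
By Lemma \ref{lem:thin}(a), $m(o)\leq(1+\delta)\ell_*$ for all $o$. Lemma \ref{lem:pointwise} then gives
\[v_1^*\leq n^{\delta+(1+\delta)\beta(\lambda)}v^*_{k_\sigma},\qquad\text{with }k_\sigma\geq n^{1-\delta}/8.\]
Since $\beta$ is bounded on $\mathscr D_\kappa$, this implies \eqref{eq:flat} when $\delta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}(ii)]
Take $\delta\leq\eps/6$ and $Z=\{o:m(o)\geq(1-5\delta)\ell_*\}$. This set depends only on the graph, and $|Z|\leq n^\eps$ by Lemma \ref{lem:thin}(c). For the eigenvalues considered, $\beta$ is bounded and at least $1/2$. If $o\notin Z$, Lemma \ref{lem:pointwise} and \eqref{eq:decay} give
\[|v_o|\leq n^{\delta+\beta(1-5\delta)}\,n^{-\beta(1-\delta)+o(1)}v_1^*\leq n^{-\delta+o(1)}v_1^*.\]
With Theorem \ref{thm:main}(i), the mass outside $Z$ is at most $1/L+L^Cn^{-2\delta+o(1)}\leq2/L$.
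\end{proof}

\section{Proof of Proposition \ref{prop:support}}\label{sec:support}

\subsection{The recursion}

Let $F(t)=\mu_d(\{|z|^2\leq t\})$. We use the following results of \cite[Theorem 1 and Sections 2--4]{CZ}. First, $F(t)<1$ for all $t<d$. Second, for $t,\eta>0$, the Hermitized resolvent at the root of the directed Poisson--Galton--Watson tree defines a random variable $X\in(0,1/\eta]$ such that
\begin{equation}\label{eq:rde}
X=\frac1{U+t/V},\qquad U=\eta+\sum_{j=1}^NX_j.
\end{equation}
Here $N\sim\mathrm{Poi}(d)$, the $X_j$ are independent copies of $X$, and $V$ is an independent copy of $U$. Third,
\[F_\eta(t)=\EE\Big[\frac t{t+UV}\Big]\]
is the mass of $\{|z|^2\leq t\}$ under a probability measure which converges weakly to $\mu_d$ as $\eta\to0$.

We compare two values $t$ and $t'$ on the same tree. Primes refer to $t'$, and $\Delta f$ stands for $f'-f$. The recursion then holds jointly, with $(X_j,X_j')$ independent copies of $(X,X')$, and $(V,V')$ an independent copy of $(U,U')$.

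By \eqref{eq:rde}, we can define a probability vector by
\[\pi=(\pi_0,\pi_*,\pi_1,\dots,\pi_N)=X\cdot(\eta,\,t/V,\,X_1,\dots,X_N).\]
Note that $\pi_*=t/(t+UV)$. Let $X^{(j)}$ be the value of $X$ when $X_j$ is removed from $U$. Then
\begin{equation}\label{eq:cavity}
X=\frac{X^{(j)}}{1+X_jX^{(j)}},\qquad\pi_j=\frac{X_jX^{(j)}}{1+X_jX^{(j)}}.
\end{equation}
Since $N$ is Poisson, $\EE\sum_{j=1}^N\Phi(X_j,X^{(j)})=d\,\EE\Phi(Y,Z)$, where $Y,Z$ are independent copies of $X$. In particular,
\begin{equation}\label{eq:swap}
\EE\sum_{j=1}^N\Phi(X_j,X^{(j)})=\EE\sum_{j=1}^N\Phi(X^{(j)},X_j).
\end{equation}
The same holds jointly for the two values of the parameter. All the logarithms below are integrable, since $\eta\leq1/X\leq\eta+(N+t)/\eta$.

\begin{lemma}\label{lem:entropy}
Let $\mathcal D=\sum_i\Delta\pi_i\,\Delta\log(\pi_i(1-\pi_i))$. Then $\mathcal D\geq0$ and $\EE\mathcal D\leq\Delta F_\eta\,\Delta\log t$. Moreover, for two probability vectors with at least three coordinates, all positive, $\mathcal D$ vanishes only if the vectors are equal.
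\end{lemma}

\begin{proof}
With two coordinates, $\mathcal D=0$. With at least three, put $y=\Delta\pi$ and $\varphi(x)=x(1-x)/(1-2x)$. Then $\mathcal D$ is the average of $\sum_iy_i^2/\varphi(x_i)$ over the points $x$ of the segment $[\pi,\pi']$. We check that this form is positive definite on $\{\sum y_i=0\}$. This is clear if all the $x_i$ are at most $1/2$, since at most one of them equals $1/2$. Suppose that $x_1>1/2$. The case $y_1=0$ is clear again. Otherwise, since $\varphi(x)/x$ is strictly increasing on $(0,1/2)$, the Cauchy--Schwarz inequality gives
\[\sum_{i\neq1}\frac{y_i^2}{\varphi(x_i)}\geq\frac{y_1^2}{\sum_{i\neq1}\varphi(x_i)}>\frac{y_1^2}{\varphi(1-x_1)}=-\frac{y_1^2}{\varphi(x_1)}.\]

We now bound the three kinds of terms in $\EE\mathcal D$.
\begin{itemize}
\item Since $\pi_0=\eta X$, the term $i=0$ is at most $\Delta\pi_0\,\Delta\log X$. This is nonnegative, so the term is at most $2\Delta\pi_0\,\Delta\log X$.
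\item We have $\pi_*(1-\pi_*)=tX\tilde X$, where $\tilde X$ is $X$ with $U$ and $V$ exchanged. This exchange fixes $\pi_*$. So the term $i=*$ has expectation $\Delta F_\eta\,\Delta\log t+2\EE[\Delta\pi_*\,\Delta\log X]$.
\item By \eqref{eq:cavity}, $\pi_j(1-\pi_j)$ is the product of $X$ and of the same expression with $X_j$ and $X^{(j)}$ exchanged. By \eqref{eq:swap}, the terms $j\geq1$ have total expectation $2\EE\sum_{j\geq1}\Delta\pi_j\,\Delta\log X$.
\end{itemize}
We add these contributions and use $\sum_i\Delta\pi_i=0$.
\end{proof}

\subsection{Removing the regularization}

\begin{lemma}\label{lem:limit}
Let $\eta\to0$ while $t$ converges to a point of $(0,d)$. Every limit law of $X$ on $[0,\infty]$ satisfies $\PP(X=\infty)=0$ and $\PP(X>0)=1-q$.
\end{lemma}

\begin{proof}
The map in \eqref{eq:rde} is continuous on $[0,\infty]^2$, so the limit solves \eqref{eq:rde} with $\eta=0$. Thus $a=\PP(X=\infty)$ and $b=\PP(X>0)$ satisfy
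\[a=\e^{-db}(1-\e^{-da}),\qquad b=\e^{-da}(1-\e^{-db}).\]
Suppose that $a>0$. Then $a/(\e^{da}-1)=\e^{-d(a+b)}=b/(\e^{db}-1)$, so $a=b$ and the limit is supported on $\{0,\infty\}$. Before the limit, \eqref{eq:swap} shows that
\[\Sigma=\sum_{j=1}^N\pi_j\big(\one_{X_j>1}-\one_{X^{(j)}>1}\big)\in[-1,1]\]
has mean zero. With probability $1-o(1)$, each of $V,X_1,\dots,X_N$ is either \emph{small} (close to $0$) or \emph{big} (close to $\infty$). Then $X^{(j)}>1$ exactly when $V$ is big and no $X_i$ with $i\neq j$ is big. Let $K$ be the number of big $X_j$. There are four cases.
\begin{itemize}
\item If $V$ is small and $U$ is big, then $\Sigma=UV/(t+UV)+o(1)$.
\item If $V$ is big and $U$ is small, then $\Sigma\geq-UV/(t+UV)$.
\item If $V$ is big and $K\geq2$, then $\Sigma=1-o(1)$.
\item Otherwise, $\Sigma=0$.
\end{itemize}
By the symmetry between $U$ and $V$, the first two cases together contribute at least $-o(1)$ to $\EE\Sigma$. The third case has probability bounded away from zero. This contradicts $\EE\Sigma=0$.

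So $a=0$ and $b=1-\e^{-db}$, that is, $b\in\{0,1-q\}$. If $b=0$, then $F_\eta(t)\to1$. This would force $F$ to reach $1$ before $d$, which is excluded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:support}]
Consider a sequence of parameters along which $\eta\to0$, both $t$ and $t'$ converge in $(0,d)$, and $\Delta F_\eta\,\Delta\log t\to0$. We claim that $t$ and $t'$ have the same limit, and that $\Delta F_\eta\to0$ along a subsequence.

By Lemma \ref{lem:limit}, along a subsequence, $(X,X')$ converges in law on $[0,\infty)^2$ to a solution of the joint recursion with $\eta=0$. We keep the same letters for the limits. The number $\PP(X+X'>0)$ is a positive solution of $b=1-\e^{-db}$, so it equals $1-q$. Hence the events $\{X>0\}$ and $\{X'>0\}$ coincide almost surely.

Consider the event $\{N=2,\ X_1,X_2,V>0\}$, which has positive probability. On this event the term $i=0$ of $\mathcal D$ vanishes in the limit, and the three other terms are continuous. By Lemma \ref{lem:entropy} and Fatou's lemma, the limit of $\mathcal D$ is almost surely zero there. So $(\pi_*,\pi_1,\pi_2)=(\pi_*',\pi_1',\pi_2')$, which means that
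\[\frac{X_1'}{X_1}=\frac{X_2'}{X_2}=\frac{t'V}{tV'}.\]
The first two ratios are independent, so they are equal to a constant $c>0$. Thus $X'=cX$, $U'=cU$ and $V'=cV$ almost surely, and the last equality gives $t'=c^2t$. The recursion now yields
\[X'=\frac1{cU+ct/V}=\frac Xc.\]
Hence $c=1$, $t=t'$ and $(U,V)=(U',V')$. This proves the claim.

Suppose that $F$ is constant on an open subinterval of $(0,d)$. Two fixed points $t<t'$ of this interval satisfy $\Delta F_\eta\to0$, which contradicts the claim. Suppose next that $F$ jumps at some $t_0\in(0,d)$. Take continuity points $t\uparrow t_0$ and $t'\downarrow t_0$, and let $\eta\to0$ fast enough that $\Delta F_\eta$ converges to the size of the jump. Since $\Delta\log t\to0$, this also contradicts the claim.
\end{proof}

\end{document}
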